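\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Bl}{\operatorname{B\ell}}
\newcommand{\bp}{\noindent{\sc Proof: }}
\newcommand{\eop}{\nopagebreak\hspace*{\fill}$\diamond$\medskip}

\title{Homotopy groups of diffeomorphism groups of $4$-manifolds\\ from planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

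\begin{document}
\maketitle

\begin{abstract}
Let $M$ be $S^1\times D^3$, the $4$-torus, or a closed oriented $4$-manifold of negative curvature. We prove that every homotopy group of the diffeomorphism group of $M$ has infinite rank, and that the same is true for its image in the corresponding homotopy group of the homeomorphism group. For $S^1\times D^3$ and for hyperbolic manifolds, the case of $\pi_0$ is due to Budney and Gabai. Our classes are detected by configuration space integrals attached to trivalent planar graphs whose cycles all wind nontrivially around $S^1$. We evaluate these integrals with explicit propagators, modelled on the Morse propagators of Kuperberg and Lescop.
\end{abstract}

\tableofcontents

\section{Introduction}

In this article, $\Diff(M)$ and $\Homeo(M)$ are the groups of diffeomorphisms and of homeomorphisms of a compact manifold $M$ that fix $\partial M$ pointwise. A group has \emph{infinite rank} if it contains a free abelian group on infinitely many generators.

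\subsection{General introduction}

When $M$ is the solid torus, the $3$-torus or a closed hyperbolic $3$-manifold, the identity component of $\Diff(M)$ has the homotopy type of a point or of a torus, by work of Hatcher \cite{Ha76,Ha83} and Gabai \cite{Ga}. Dimension four is different. Budney and Gabai \cite{BG1}, and Watanabe \cite{Wa2}, discovered that $\pi_0\Diff(S^1\times D^3)$ has infinite rank. Budney and Gabai \cite{BG2} then extended this to homeomorphisms and to hyperbolic manifolds. In dimension $n$, their theorem concerns the single homotopy group $\pi_{n-4}$. Niu \cite{Niu} recently obtained the corresponding result for $\pi_0$ in variable negative curvature, and other $4$-manifolds are treated in \cite{LXZ}.

These results leave open the finiteness question for all the higher homotopy groups. Watanabe \cite{Wa1} found rationally nontrivial classes in some of the groups $\pi_j\Diff(D^4)$. His construction gives finitely many independent classes in each degree, and they die in $\Homeo(D^4)$. For each $j$, gauge theory provides a simply connected closed $4$-manifold, which depends on $j$, such that $\pi_j\Diff$ is not finitely generated; see \cite{AR} and the survey \cite{Konno}. On the related smooth problem of long embeddings of codimension two, see Irikura \cite{Ir}. To our knowledge, no aspherical $4$-manifold was known for which all the homotopy groups of $\Diff$, or of $\Homeo$, are infinitely generated. We prove the following theorem.

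\begin{theorem}\label{thmmain}
Let $M$ be $S^1\times D^3$, or the torus $\TT^4$, or a closed oriented smooth $4$-manifold with a metric of negative sectional curvature. For every $j\geq 0$, the image of
$$\pi_j\Diff(M)\longrightarrow\pi_j\Homeo(M)$$
has infinite rank.
\end{theorem}

\begin{corollary}\label{corknots}
Let $\mathcal E$ be the component of the linear disk in the space of smooth embeddings of $D^2$ into $D^4$ that are standard near the boundary. Then $\pi_k\mathcal E$ has infinite rank for every $k\geq 1$.
\end{corollary}

The case $j=0$ of the theorem comes with the proof, and we claim no novelty for it. We do not compute any of these groups, and we do not treat general aspherical $4$-manifolds.

Our invariants are characteristic numbers in the style of Kontsevich \cite{Ko2}: a \emph{propagator} is placed on every edge of a trivalent graph, and the product is integrated over the configurations of the vertices. Equivariant versions of these numbers are due to March\'e and Lescop in dimension three (see \cite{Le1}), and to Watanabe \cite{Wa2} for the theta graph in dimension four. In \cite{Le2}, Lescop computes the $\Theta$-invariant of a rational homology $3$-sphere with explicit \emph{Morse propagators}, which she constructed with Kuperberg. They consist of the pairs of points on a flow line of a Morse function, together with a correction read from the Morse complex. Their supports are so small that the integral becomes a finite count. Related propagators appear in \cite{Fu}.

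This is the idea that we use. On $S^1\times\RR^3$, there is a gradient flow without zeros whose lines stay in the levels of the projection to $S^1$. A graph whose edges follow such lines cannot wind around $S^1$. We sum over planar graphs in which \emph{every} cycle winds around $S^1$. Then no cycle can collapse to a point, so that neither hidden faces nor framings occur. Furthermore, the sum vanishes on bundles that are only \emph{topologically} trivial, because such a bundle still carries a propagator that nearly stays in the levels. (A different route to topological properties of Kontsevich classes is taken in \cite{LX}.) A second explicit propagator reduces the sum to a single term for our examples.

The invariants are defined in Section~\ref{secinv}. The examples are described in Section~\ref{secformula}. They are built from the barbell diffeomorphisms of Budney and Gabai, arranged like the claspers of Watanabe \cite{Wa1}. Sections~\ref{secprop} and \ref{seccomp} contain the computation, which localises as in the work of Kuperberg and Thurston \cite{KT}. In Section~\ref{secproof}, we pass to homotopy groups and to closed manifolds.

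\subsection{Conventions and notations}

A point of $\RR^4=\RR\times\RR^3$ is written $x=(\theta(x),\bar x)$. Set
$$T(x)=(\theta(x)+1,\bar x)\qquad\mbox{and}\qquad X=\RR^4/T=S^1\times\RR^3.$$
The groups $\Diff_c(X)$ and $\Homeo_c(X)$ consist of maps with compact support. A compact family of such maps is assumed to have a common compact support. Thanks to collars, these groups have the same homotopy groups as $\Diff(S^1\times D^3)$ and $\Homeo(S^1\times D^3)$.

Homology and cohomology have real coefficients when no others are shown. Blow-ups are real and oriented: the submanifold is replaced by the sphere bundle of its normal bundle. Graphs are finite and connected, and they may have loops and multiple edges. A \emph{cycle} of a graph is an embedded circle.

We fix an integer $k\geq1$, and we set $\varepsilon=\frac1{6k}$.

\section{The invariants $z_m$}\label{secinv}

\subsection{On configuration spaces}

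A \emph{bundle} is a smooth bundle $E\to B$ over a compact oriented manifold, with fiber $X$ and structure group $\Diff_c(X)$. It is trivialised outside a compact subset of $E$. An element of $\Homeo_c(X)$ has a unique lift to $\RR^4$ that is the identity where $|\bar x|$ is large. Therefore, $E$ has a canonical infinite cyclic cover $\tilde E$ with fiber $\RR^4$, whose deck transformation is still denoted by $T$.

A \emph{projection} of $E$ is a smooth $T$-equivariant map $q\colon\tilde E\to\RR^4$ that agrees with the trivialisation over the complement of a compact subset of $E$. Partitions of unity show that projections exist, and that a projection given over $\partial B$ extends.

Let $T$ act diagonally, and set
$$W(E)=(\tilde E\times_B\tilde E)/T.$$
Let $\Delta\subset W(E)$ be the diagonal, and let $C_2(E)$ be the blow-up of $W(E)$ along $\Delta$. The involution that exchanges the two points is denoted by $\iota$. It preserves the orientation, and it acts on the spheres $S^3$ created by the blow-up with degree one.

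For an open subset $U$ of $W(E)$, let $\Bl(U)$ be its preimage in $C_2(E)$. Poincar\'e--Lefschetz duality gives
\begin{equation}\label{eqdual}
H^p_c\bigl(\Bl(U),\Bl(U)_{|\partial B}\bigr)\cong H_{8+\dim B-p}(U,U\cap\Delta).
\end{equation}
These groups vanish when $U=W(E)$, since $W(E)$ fibers over $\Delta$ with fiber $\RR^4$.

\subsection{On propagators}\label{subprop}

For a unit vector $w$ of $\RR^3$, the function $x\mapsto \bar x\cdot w$ has no critical point. Its Morse propagator is the set of pairs $(x,x+t(0,w))$ with $t>0$, and $\theta(x)=\theta(y)$ on this set. Our model propagator is a smooth average of these chains, bent at infinity.

For $a\in\RR^3$, set $\langle a\rangle=\sqrt{1+|a|^2}$. Let $\chi\colon\RR\to[0,1]$ be smooth, equal to $0$ on $]-\infty,\frac14]$ and to $1$ on $[\frac12,\infty[$. Define
$$g(a,b)=\chi\Bigl(\frac{\langle b\rangle}{\langle a\rangle}\Bigr)\,b-\chi\Bigl(\frac{\langle a\rangle}{\langle b\rangle}\Bigr)\,a.$$
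Then $g(a,b)=b-a$ near the diagonal, and $g$ vanishes only on the diagonal. Indeed, if $|a|\geq|b|$, then the coefficient of $a$ is $(-1)$, so that $g(a,b)=0$ forces $|a|=|b|$ and then $a=b$.

Let $\nu$ be a smooth radial map from $\RR^3$ to its unit ball that vanishes only at $0$, that is the identity near $0$, and such that $\nu(a)=a/|a|$ when $|a|\geq2$. Let $\omega_{S^3}$ be an antipodally invariant $3$-form on $S^3\subset\RR^4$ with integral one, supported where $|\theta(x)|\leq\varepsilon|\bar x|$. Define $\omega^0$ on $C_2(X)$ as the pull-back of $\omega_{S^3}$ by the direction of
$$\bigl(\theta(y)-\theta(x),\ \nu(g(\bar x,\bar y))\bigr).$$
The form $\omega^0$ is closed and $\iota$-invariant, and it has the following two properties.
\begin{enumerate}
\item[(P1)] Its support is contained in $\{|\theta(y)-\theta(x)|\leq\varepsilon\}$.
\item[(P2)] Where $\langle\bar x\rangle>4\langle\bar y\rangle$, it is a top-degree form in the variables $(\theta(y)-\theta(x),\bar x/|\bar x|)\in\RR\times S^2$. In particular, it is a multiple of a $2$-form in the variable $x$.
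\end{enumerate}

A \emph{propagator} of $(E,q)$ is a closed $\iota$-invariant $3$-form $\omega$ on $C_2(E)$ that coincides with $(q\times q)^*\omega^0$ outside a compact set. Its integral over the spheres created by the blow-up is locally constant, and it is one near infinity. So it is one everywhere, and $\omega$ represents the linking class on the complement of the diagonal in each fiber of $\tilde E\times_B\tilde E$.

\begin{lemma}\label{lemexist}
Propagators exist, and any propagator given over $\partial B$ extends. Assume that $B$ is closed. Let $U$ be an $\iota$-invariant open subset of $W(E)$ that contains $\{|\theta(q(y))-\theta(q(x))|\leq\varepsilon\}$, and such that $H_*(U,\Delta)=0$. Then there is a propagator supported in $\Bl(U)$.
\end{lemma}
\bp
For the first sentence, take $U=W(E)$. The form $(q\times q)^*\omega^0$ is defined and smooth on $C_2(E)$, except over a compact set of pairs such that $q(x)=q(y)$. This set lies in $U$. Let $\rho$ be a function with compact support in $U$ that is equal to one near this set, and put $\omega_1=(1-\rho)(q\times q)^*\omega^0$. If a propagator is given over $\partial B$, add a form with compact support to $\omega_1$ in order to match it. Then $d\omega_1$ has compact support in $\Bl(U)$ and it vanishes over $\partial B$. By \eqref{eqdual}, $d\omega_1=d\eta$ for a form $\eta$ with the same two properties. The average of $\omega_1-\eta$ and $\iota^*(\omega_1-\eta)$ is a propagator. It is supported in $\Bl(U)$ by (P1).
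\eop

\subsection{On marked graphs}

A \emph{marked graph} is a graph $\Gamma$ with ordered edges and with vertices of valence at least three, equipped with a class $\phi\in H^1(\Gamma;\ZZ)$ that \emph{does not vanish on any cycle}. If an edge $e$ is not a loop, then the contracted graph $\Gamma/e$ is again marked.

Orient the edges and represent $\phi$ by a cocycle. Let $W_\Gamma$ be the space of families $(x_v)$ of points in a fiber of $\tilde E$, indexed by the vertices of $\Gamma$, modulo the diagonal action of $T$. An edge $e$ from $v$ to $w$ defines the map
$$p_e\colon W_\Gamma\to W(E),\qquad p_e(x)=(x_v,T^{\phi(e)}x_w).$$
If a set of edges contains a cycle, then the corresponding $p_e^{-1}(\Delta)$ have no common point. Otherwise, this set is a forest, and they are submanifolds of codimension four that meet transversally. Blow all of them up. This gives a manifold with corners $C_\Gamma$, on which the $p_e$ lift to smooth maps to $C_2(E)$.

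Apart from $C_{\Gamma|\partial B}$, the codimension one faces of $C_\Gamma$ correspond to the edges $e$ that are not loops. The face of $e$ is an $S^3$-bundle over $C_{\Gamma/e}$. On this face, $p_{e'}$ factors through $C_{\Gamma/e}$ for every other edge $e'$.

For a propagator $\omega$, set
$$\omega_\Gamma=p_{e_1}^*\omega\wedge p_{e_2}^*\omega\wedge\cdots,$$
where $e_1,e_2,\dots$ are the edges of $\Gamma$.

\begin{lemma}\label{lemcompact}
The form $\omega_\Gamma$ has compact support.
\end{lemma}
\bp
Set $r(x)=\langle\overline{q(x)}\rangle$. Choose $R$ such that $\omega=(q\times q)^*\omega^0$ as soon as one of the two points satisfies $r>R$. Let $N$ be the number of vertices, and assume that $r(x_v)>4^{N+1}R$ for some $v$. One of the $N$ intervals $]4^iR,4^{i+1}R]$, $1\leq i\leq N$, contains no $r(x_w)$. Let $A$ be the nonempty set of vertices above this interval.

An edge with two ends in $A$ contributes a $3$-form in the variables $q(x_v)$, $v\in A$. By (P2), an edge with one end in $A$ contributes a multiple of a $2$-form in these variables. There are at least $3|A|$ half-edges in $A$. So $\omega_\Gamma$ is a multiple of a form of degree at least $\frac92|A|$ in $4|A|$ variables, and it vanishes at our configuration.

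Thus the $r(x_v)$ are bounded on the support of $\omega_\Gamma$. By (P1), the difference $\theta(q(y))-\theta(q(x))$ is bounded on the support of $\omega$. Since $\Gamma$ is connected, the lemma follows.
\eop

Orient $C_\Gamma$ by the base followed by the vertices. The order of the vertices does not matter. The integral
$$I(\Gamma;B)=\int_{C_\Gamma}\omega_\Gamma$$
depends neither on the cocycle that represents $\phi$, nor on the orientations of the edges, since $\omega$ is $\iota$-invariant. A permutation of the edges multiplies it by its signature.

Assume that $\Gamma$ is trivalent with $2k$ vertices. Then $\omega_\Gamma$ has degree $9k$, and the fibers of $C_\Gamma$ have dimension $8k$. When $\dim B=k+1$, the Stokes theorem and integration along the spheres give
\begin{equation}\label{eqstokes}
I(\Gamma;\partial B)=\pm\sum_{i\,:\,e_i\ \mathrm{is\ not\ a\ loop}}(-1)^i\,I(\Gamma/e_i;B),
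\end{equation}
where the first sign depends only on $k$.

\subsection{On the invariant $z_m$ of a bundle}

Let $\CG_k$ be the finite set of trivalent graphs with $2k$ vertices embedded in the oriented sphere $S^2$, with faces numbered from $1$ to $n=k+2$, up to orientation-preserving homeomorphism. Since $n\geq3$, these objects have no nontrivial automorphisms.

We use the ribbon graph decomposition of the oriented manifold $\mathcal M_{0,n}\times\RR_+^n$, where $\mathcal M_{0,n}$ is the moduli space of $n$ numbered points on the sphere \cite[Section 2]{Ko1}. Its cells correspond to the graphs in $S^2$ with $n$ numbered faces and with vertices of valence at least three, and the coordinates of a cell are the lengths of the edges. The top cells correspond to $\CG_k$. The codimension one faces of a top cell are obtained by contracting an edge that is not a loop.

Order the edges of each $\Gamma\in\CG_k$ so that these coordinates induce the orientation of the manifold. Each cell of codimension one is adjacent to two top cells, which induce opposite orientations on it. Therefore,
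\begin{equation}\label{eqcycle}
\sum_{\Gamma\in\CG_k}\ \sum_{i\,:\,e_i\ \mathrm{is\ not\ a\ loop}}(-1)^i\,\Gamma/e_i=0,
\end{equation}
where an odd permutation of the edges acts by $(-1)$.

Set
$$h=(h_1,\dots,h_n)=\Bigl(1,2,\dots,n-1,-\frac{n(n-1)}2\Bigr).$$
The $h_i$ are distinct, their sum is zero, and no nonempty proper subfamily has sum zero. For an integer $m\geq1$, equip a graph in $S^2$ with $n$ numbered faces with the class $\phi_m$ that maps the boundary of the face $i$ to $mh_i$. This is compatible with contractions. A cycle bounds a nonempty proper set of faces, so that $\phi_m$ is a marking. For a bundle $E$ over a closed $k$-manifold $B$, define
$$z_m(E)=\sum_{\Gamma\in\CG_k}I\bigl((\Gamma,\phi_m);B\bigr).$$

\begin{example}
The set $\CG_1$ consists of one theta graph and three dumbbells. The class $\phi_m$ of the theta graph is represented by the labels $0$, $m$ and $3m$ on its edges. The use of the three faces of the theta graph already appears in the weights of \cite[Section 2]{Wa2}.
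\end{example}

\begin{theorem}\label{thminv}
The number $z_m(E)$ depends neither on $q$ nor on $\omega$. It is a bordism invariant of bundles, and it is multiplied by the degree under pull-back by a map between closed connected $k$-manifolds. It induces a homomorphism
$$z_m\colon\pi_k(B\Diff_c(X))\to\RR$$
that vanishes on the kernel of the map to $\pi_k(B\Homeo_c(X))$.
\end{theorem}
\bp
By Lemma~\ref{lemexist}, a projection and a propagator given over the boundary of a $(k+1)$-manifold extend. Then \eqref{eqstokes} and \eqref{eqcycle} show that $z_m$ vanishes on this boundary. This proves the independence, the bordism invariance, and hence the additivity on $\pi_k$. The pull-back of a propagator is a propagator, which proves the assertion about degrees.

Now assume that there is a fiberwise homeomorphism $\Phi\colon E\to B\times X$ that agrees with the trivialisation outside a compact set. The lift of $\Phi$, followed by $\theta$, is a continuous function $\theta'$ on $\tilde E$ such that $\theta'\circ T=\theta'+1$. Choose a projection $q$ such that $|\theta\circ q-\theta'|<\varepsilon/2$, and set
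$$U=\{(x,y)\in W(E)\ ;\ |\theta'(y)-\theta'(x)|<3\varepsilon\}.$$
Transported by $\Phi$, the straight line homotopy from $y$ to $x$ retracts $U$ onto $\Delta$. So Lemma~\ref{lemexist} provides a propagator supported in $\Bl(U)$.

Let $\Gamma\in\CG_k$. On the support of $\omega_\Gamma$, every edge $e$ from $v$ to $w$ satisfies
$$|\theta'(x_w)+\phi_m(e)-\theta'(x_v)|<3\varepsilon.$$
Add these inequalities along a cycle, which has at most $2k$ edges. The absolute value of $\phi_m$ on this cycle would be less than $6k\varepsilon=1$. This is impossible, so that $\omega_\Gamma=0$ and $z_m(E)=0$.
\eop

\section{The formula for $z_m$ on bundles built from barbells}\label{secformula}

\subsection{On barbell diffeomorphisms}\label{subbarbell}

The \emph{barbell} is the boundary connected sum $\CB=(S^2\times D^2)\,\natural\,(S^2\times D^2)$. For $a=1,2$, let $S_a$ be the core sphere of the summand $a$, and let $D_a$ be a transverse disk $\{*\}\times D^2$. The barbell is the exterior of two parallel arcs in $D^4$, whose meridians are $S_1$ and $S_2$. Swinging one arc once around a meridian sphere of the other one gives a loop of embeddings. Isotopy extension then produces the \emph{barbell diffeomorphism} $f$, with compact support in the interior of $\CB$ \cite{BG1}. We use two of its properties, which are established in \cite[Section 2]{BG2}.
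\begin{enumerate}
\item[(B1)] The cycle $f(D_1)-D_1$ is homologous to $\pm S_2$ in $\CB$.
\item[(B2)] When a $3$-handle is attached to $\CB$ along a parallel of $S_1$ or of $S_2$, the extension of $f$ by the identity is isotopic to the identity relative to the boundary.
\end{enumerate}
The second property holds because the handle fills in one of the arcs, and then the loop of embeddings can be contracted.

Let $\Sigma_1$ and $\Sigma_2$ be two copies of the complement of an open ball in $S^1\times S^2$. Let $N_a$ be a collar of $\partial\Sigma_a$. Set
$$V=(\Sigma_1\times[-1,1])\,\natural\,(\Sigma_2\times[-1,1]),$$
where the sum is performed along balls in the $\partial\Sigma_a\times[-1,1]$. Identify $\CB$ with
$$(N_1\times[-1,1])\,\natural\,(N_2\times[-1,1])\subset V,$$
and extend $f$ by the identity to $V$. The sphere $S_a$ bounds a copy of $\Sigma_a$ in the interior of $V$.

Outside its collar, $\Sigma_a$ contains a circle $S^1\times\{*\}$ and a sphere $\{*\}\times S^2$. Let $c_a$ be the copy of the circle at height $\frac12$, and let $s_a$ be the copy of the sphere at height $-\frac12$. Then $V$ is a boundary connected sum of trivial tubular neighborhoods of $c_1$, $s_1$, $c_2$ and $s_2$. In particular, $\partial V$ is connected, and $V$ has the homotopy type of a $2$-complex.

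Choose a closed $1$-form $c_a^*$ and a closed $2$-form $s_a^*$, pulled back from $\Sigma_a$ and supported outside $N_a$, whose integrals over $c_a$ and $s_a$ are one. Extend them by zero to $V$. With $1$, they represent a basis of $H^*(V)$. Set
$$v_a=c_a^*\wedge s_a^*.$$
This is the pull-back of a $3$-form on $\Sigma_a$ whose integral is $\pm1$.

\subsection{A bundle associated with a planar graph}\label{subbundle}

Fix $\Gamma_0\in\CG_k$ as follows. It is the theta graph when $k=1$, the tetrahedron when $k=2$, and the prism over a $k$-gon when $k\geq3$. Choose a perfect matching $\mu_1,\dots,\mu_k$ of $\Gamma_0$; for the prism, take the edges that join the two $k$-gons. The remaining edges form disjoint cycles. Orient these cycles, and call their edges \emph{arrows}. Each vertex is the origin of one arrow and the end of one arrow.

Fix $m\geq1$. Represent $\phi_m$ on $\Gamma_0$ by a cocycle $\phi^0$ that vanishes on the $\mu_j$. For each $j$, take a copy $V_j$ of $V$, and name its two halves after the two ends of $\mu_j$. Thus every vertex $u$ of $\Gamma_0$ has a circle $c_u$ and a sphere $s_u$.

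We embed the $V_j$ into $\RR^4$. Choose disjoint balls in $X$, one for each arrow. In the ball of an arrow $e$, choose a Hopf link made of a circle and a $2$-sphere, and a disk $D_e$ bounded by the circle that meets the sphere once. If $e$ goes from $u$ to $u'$, lift this link to $\RR^4$ and call its components
$$c_u\qquad\mbox{and}\qquad T^{\phi^0(e)}s_{u'}.$$
For each $j$, join the two circles and the two spheres that belong to $V_j$ by three arcs in $\RR^4$. By general position, the images of the arcs in $X$ are embedded and disjoint, and they meet the links and the disks only at their ends. Thickening gives orientation-preserving embeddings of the $V_j$ into $\RR^4$, all of whose translates under the powers of $T$ are disjoint.

Any two normal vector fields along a circle in a $4$-manifold are homotopic. So we may assume that $D_e$ leaves $c_u$ along the vertical annulus from height $\frac12$ to height $1$ in $\Sigma_u\times[-1,1]$. It meets the $V_j$ only along this annulus and near its intersection with the sphere.

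We also regard the $V_j$ as subsets of $X$. Let $f_j\in\Diff_c(X)$ be the copy of $f$ supported in $V_j$. The $f_j$ commute. Define the bundle $E_m$ over $\TT^k$ as the quotient of $[0,1]^k\times X$ in which $(t,x)$, with $t_j=1$, is identified with $(t',f_j(x))$, where $t'$ is obtained from $t$ by replacing $t_j$ with $0$.

\begin{proposition}\label{propfacets}
The restriction of $E_m$ to each subtorus $\{t_j=0\}$ is trivial.
\end{proposition}
\bp
Assume that $k\geq2$. Suppose that an arrow $e$ starts at an end $u$ of $\mu_i$ and arrives at an end of $\mu_j$. Let $V_i^+$ be the union of $V_i$ and a thin neighborhood of $D_e$ in $X$. It meets no $V_l$ other than $V_i$ and $V_j$.

The manifold $V_i^+$ is obtained by attaching a $2$-handle to $V_i$ along a circle $S^1\times\{*\}$ of $(\Sigma_u\setminus N_u)\times\{1\}$. Whatever the framing is, the corresponding surgery turns $S^1\times S^2$ into $S^3$, and hence it turns $\Sigma_u\setminus N_u$ into a ball. A collar of this ball in $V_i^+$ is a $3$-handle as in (B2). So $f_i$ is isotopic to the identity with support in $V_i^+$. Once $f_j$ has been replaced by the identity, this isotopy commutes with all the remaining $f_l$, $l\neq i$. Therefore, $f_i$ can be replaced by the identity without changing the bundle.

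Over $\{t_j=0\}$, the diffeomorphism $f_j$ is absent. One of the cycles of arrows meets all the $\mu_i$. Following it backwards from $\mu_j$, we remove the $f_i$ one after the other.
\eop

\subsection{Statement of the formula}

\begin{theorem}\label{thmformula}
For all integers $m,m'\geq1$,
$$z_{m'}(E_m)=\begin{cases}\pm1&\mbox{if }m'=m,\\ 0&\mbox{otherwise.}\end{cases}$$
\end{theorem}

The proof occupies the next two sections.

\section{A propagator associated with the barbells}\label{secprop}

Write $W=W(X)$ for the fiber of $W(E_m)$. Let $F_j$ be the diffeomorphism $f_j\times f_j$ of $W$, or its lift to $C_2(X)$.

A \emph{block} is a subset $V_i\times T^pV_j$ of $W$, with $p\in\ZZ$. The blocks are disjoint. The blocks $V_j\times V_j$ are called \emph{singular}. The other ones are called \emph{regular}, and they do not meet $\Delta$.

On a regular block, the linking class has a unique representative $\Lambda$ that is a linear combination of forms $c_u^*(x)\wedge s_{u'}^*(y)$ and $s_{u'}^*(x)\wedge c_u^*(y)$. Its coefficients are linking numbers. So each arrow $e$ from $u$ to $u'$ contributes a term $\pm c_u^*(x)\wedge s_{u'}^*(y)$ to the block that contains $c_u\times T^{\phi^0(e)}s_{u'}$, and it contributes the image of this term under $\iota$. There are no other terms. These blocks are regular, since $\phi^0$ vanishes on no cycle.

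Choose a projection $q\colon\RR^4\to\RR^4$ of $X$ that is constant on each $V_j$. It is invariant under the $f_j$, so that it defines a projection of $E_m$.

\subsection{A propagator of the fiber}

Remove a collar from $\CB$ to get $\CB'$, and remove a thinner collar from $V$ to get $V'$. Do this so that the interior of $\CB'$ contains the support of $f$, and so that the interior of $V'$ contains $\CB'$, the $c_a$ and the $s_a$.

\begin{proposition}\label{propnorm}
There is a propagator $\omega'$ of $(X,q)$ with the following properties.
\begin{enumerate}
\item It is equal to $\Lambda$ on every regular block.
\item For every $j$, the form $F_j^*\omega'-\omega'$ has compact support over the interior of $V_j\times V_j$.
\item Near $\CB'_j\times\partial V_j$, it is pulled back from the second factor.
\end{enumerate}
\end{proposition}
\bp
Let $\omega^1$ be a propagator of $(X,q)$. On every regular block, $\omega^1-\Lambda$ is exact. On all but finitely many of them, both forms vanish. After subtracting the differential of a form with compact support, we may assume that $\omega^1=\Lambda$ on all regular blocks. We restore the $\iota$-invariance at the end.

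Pick a point $b\in\CB'$. For a form $\alpha$ on $V'$, set
$$\Pi\alpha=\alpha(b)+\sum_{a=1}^2\Bigl(\int_{c_a}\alpha\Bigr)c_a^*+\sum_{a=1}^2\Bigl(\int_{s_a}\alpha\Bigr)s_a^*,$$
where each term is zero unless $\alpha$ has the appropriate degree. The chain map $\Pi$ is a projection that induces the identity in cohomology. By Hodge theory, there is a continuous linear operator $\kappa$ such that $1-\Pi=d\kappa+\kappa d$. Replacing $\kappa$ by $\kappa(1-\Pi)$, we get $\kappa\Pi=0$.

Let $\rho$ be a function with compact support in the interior of $\CB\cap V'$ that is equal to one near $\CB'$. Copy the operator $\rho\kappa$ to all the translates of all the $V'_j$. This defines an operator $K$ on the forms of $\RR^4$, which commutes with $T$. Set
$$Q=1-dK-Kd.$$
Near a translate of $\CB'_j$, the form $Q\alpha$ coincides with $\Pi\alpha$. So it is a constant function if $\alpha$ is a function, and it is zero in positive degrees. In particular, $f_j^*Q=Q$.

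Since these operators are continuous, they act in each variable on the forms of a product, with the usual sign rule. Let $\CU$ be the complement in $W$ of $\Delta$ and of the $V_j'\times V_j'$. If $(x,y)\in\CU$ and $x\in T^pV'_j$, then $T^pV'_j\times\{y\}\subset\CU$, and symmetrically. Therefore, $K_x$, $K_y$, $Q_x$ and $Q_y$ act on the forms of $\CU$, and
$$\omega^1-Q_xQ_y\omega^1=d\lambda,\qquad\mbox{where}\qquad\lambda=(K_x+Q_xK_y)\omega^1.$$
The form $\lambda$ vanishes on the regular blocks, because $\kappa$ kills the $c_a^*$ and the $s_a^*$. It vanishes outside a compact subset of $W$, because $\kappa$ kills the constants and $q$ is constant on each $V_j$. It vanishes near the points of $\Delta$ that are outside the $V'_j\times V'_j$, because of the factor $\rho$.

Let $\rho'$ be a function on $W$ that is zero near the $V'_j\times V'_j$, and one outside a compact subset of the interiors of the singular blocks. Set
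$$\omega''=\omega^1-d(\rho'\lambda).$$
This form has the first property. Outside the above compact subset, it is equal to $Q_xQ_y\omega^1$, which is invariant under the $F_j$, and which is pulled back from the second factor when $x$ is near $\CB'_j$. On the singular blocks other than $V_j\times V_j$, the map $F_j$ is the identity. So $\omega''$ has the three properties.

The form $\iota^*\omega''$ has them as well, since $\iota^*\Lambda=\Lambda$ and since the roles of $x$ and $y$ in $Q_xQ_y\omega^1$ are symmetric. Let $\omega'$ be the average of $\omega''$ and $\iota^*\omega''$.
\eop

\subsection{A propagator of $E_m$}

Let $U_j$ be the interior of $V_j\times V_j$. By \eqref{eqdual},
$$H^3_c(\Bl(U_j))\cong H_5(V\times V,\Delta)=0,$$
since $V$ has the homotopy type of a $2$-complex. So there is an $\iota$-invariant $2$-form $\xi_j$ with compact support in $\Bl(U_j)$ such that
$$d\xi_j=F_j^*\omega'-\omega'.$$
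Let $\beta\colon[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. Since $F_i^*\xi_j=\xi_j$ for $i\neq j$, the form
\begin{equation}\label{eqomega}
\omega=\omega'+\sum_{j=1}^k d\bigl(\beta(t_j)\,\xi_j\bigr)
\end{equation}
on $[0,1]^k\times C_2(X)$ descends to a propagator of $(E_m,q)$.

\section{Computation of $z_{m'}(E_m)$}\label{seccomp}

\subsection{The contribution of one barbell}

In this subsection, we drop the index $j$ and we use the notation of Subsection~\ref{subbarbell}.

\begin{lemma}\label{lemlocal}
For $a=1,2$,
$$\int_{V\times V}\xi\wedge v_a(x)\wedge v_a(y)=0,\qquad\mbox{and}\qquad\int_{V\times V}\xi\wedge v_1(x)\wedge v_2(y)=\pm1.$$
\end{lemma}
\bp
The involution $\iota$ preserves the orientation and the form $\xi$, and it changes the sign of $v_a(x)\wedge v_a(y)$. This proves the first equality.

The form $v_1$ has a primitive $\sigma$ that is pulled back from $\Sigma_1$. On $N_1\cong S^2\times[0,1]$, the form $\sigma$ is closed with period $\pm1$. So we may assume that it is pulled back there from a form supported in a small disk of $S^2$, away from the ball of the boundary connected sum. Extend $\sigma$ by zero to $V$. On $\CB$, it is Poincar\'e dual to $\pm D_1$. Set
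$$\tau=(f^{-1})^*\sigma-\sigma.$$
This closed form is supported in $\CB'$, and (B1) shows that it is Poincar\'e dual to $\pm S_2$.

The form $\sigma(x)\wedge v_2(y)$ vanishes near the diagonal, its differential is $v_1(x)\wedge v_2(y)$, and $f$ is the identity on the support of $v_2$. The Stokes theorem and a change of variables give
\begin{align*}
\int_{V\times V}\xi\wedge v_1(x)\wedge v_2(y)&=-\int_{V\times V}(F^*\omega'-\omega')\wedge\sigma(x)\wedge v_2(y)\\
&=-\int_{V\times V}\omega'\wedge\tau(x)\wedge v_2(y).
\end{align*}
Up to sign, the last integral is an average of the integrals of $\omega'\wedge\tau(x)$ over the products $\CB'\times J$, where $J$ runs over the arcs $\{*\}\times[-1,1]$ of $(\Sigma_2\setminus N_2)\times[-1,1]$. This average has total mass one.

Close such an arc $J$ by a path $J'$ in $\partial V$. By the third property of Proposition~\ref{propnorm}, the form $\omega'$ vanishes on $\CB'\times J'$. So the integral over $\CB'\times J$ is the linking number of $S_2$ and $J\cup J'$, up to a sign that does not depend on $J$. This loop crosses the copy of $\Sigma_2$ bounded by $S_2$ exactly once, always in the same direction.
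\eop

\subsection{Proof of Theorem~\ref{thmformula}}

Let $\Gamma\in\CG_k$ be marked by a cocycle $\phi$ that represents $\phi_{m'}$. Expand $\omega_\Gamma$ by means of \eqref{eqomega}. A term with a nonzero integral contains all the $dt_j$. So it singles out $k$ distinct edges $e(1),\dots,e(k)$ of $\Gamma$, where $e(j)$ carries $\beta'(t_j)\,dt_j\wedge\xi_j$.

The edge $e(j)$ is mapped to the singular block $V_j\times V_j$. It is not a loop, since $\phi$ does not vanish on loops. Hence the $e(j)$ form a perfect matching of $\Gamma$, and each vertex $v$ lies in some $T^{p(v)}V_{j(v)}$. Any other edge is mapped to a regular block: otherwise it would form a cycle on which $\phi$ vanishes, either alone or with some $e(j)$. So every other edge carries $\Lambda$.

Expand these forms $\Lambda$. A term assigns an arrow of $\Gamma_0$ to each edge outside the matching, and it places two forms of type $c_u^*$ or $s_u^*$ at each vertex $v$ of $\Gamma$. The product of these two forms is zero unless they are $c_u^*$ and $s_u^*$ for the same end $u$ of $\mu_{j(v)}$. Set $\psi(v)=u$. The integral of the term is, up to sign, a product of $k$ integrals as in Lemma~\ref{lemlocal}. It is $\pm1$ if $\psi$ maps the two ends of $e(j)$ to the two ends of $\mu_j$ for every $j$, and it is zero otherwise.

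In the first case, $\psi$ is a bijection on the vertices and on the half-edges, so that it is an isomorphism of abstract graphs from $\Gamma$ to $\Gamma_0$. The block of an edge $e$ from $v$ to $w$ is the one prescribed by $\psi(e)$ if and only if
$$\phi(e)+p(w)-p(v)=\phi^0(\psi(e)).$$
These equations have a solution $p$ if and only if $\psi^*\phi_m=\phi_{m'}$. The solution is then unique up to a constant, and this constant disappears in the quotient by $T$. Conversely, an isomorphism $\psi$ determines the matching and the chosen terms.

Therefore, $z_{m'}(E_m)$ is a sum of terms $\pm1$ indexed by the pairs $(\Gamma,\psi)$, where $\Gamma\in\CG_k$ and $\psi\colon\Gamma\to\Gamma_0$ is an isomorphism of abstract graphs such that $\psi^*\phi_m=\phi_{m'}$.

The elements of $\CG_k$ have no nontrivial automorphisms. So such a pair amounts to an embedding of $\Gamma_0$ in the oriented sphere, with a numbering of its faces for which $\phi^0$ maps the boundary of the face $i$ to $m'h_i$. The graph $\Gamma_0$ has exactly two embeddings, which are mirror images. This is clear for the theta graph, and it is a theorem of Whitney \cite{Wh} in the other cases, where $\Gamma_0$ is $3$-connected. The values of $\phi^0$ on their faces are the $mh_i$ and the $(-mh_i)$, respectively.

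The family $(-mh_i)$ has a single positive term, whereas $(m'h_i)$ has $n-1\geq2$ of them. The family $(mh_i)$ is a permutation of $(m'h_i)$ only when $m=m'$, and the permutation is then unique. So there is exactly one pair when $m=m'$, and there is none otherwise.
\eop

\section{Concluding the proof of Theorem~\ref{thmmain}}\label{secproof}

\subsection{From tori to spheres}\label{subspheres}

Stacking in one direction of $D^3$ makes the connected space $B\Diff(S^1\times D^3)$ an algebra over the operad of little intervals. So this space is weakly equivalent to a topological group $G$. Let $\varphi_0\colon\TT^k\to G$ be a based map that classifies $E_m$. Let $r_j$ be the self-map of $\TT^k$ that replaces $t_j$ by $0$, and define inductively
$$\varphi_j=\varphi_{j-1}\cdot(\varphi_{j-1}\circ r_j)^{-1}.$$
Then $\varphi_j$ is constant on the subtori $\{t_i=0\}$ for $i\leq j$. By Proposition~\ref{propfacets} and by induction, $\varphi_{j-1}\circ r_j$ is null-homotopic, so that $\varphi_j$ is homotopic to $\varphi_0$. Thus $\varphi_k$ factors through the degree one map $\TT^k\to S^k$, and it defines a class
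$$\zeta_m\in\pi_k\bigl(B\Diff(S^1\times D^3)\bigr)=\pi_{k-1}\Diff(S^1\times D^3).$$
By Theorems~\ref{thminv} and \ref{thmformula}, $z_{m'}(\zeta_m)$ is $\pm1$ if $m=m'$ and it is zero otherwise. If an integral combination of the $\zeta_m$ vanishes in $\pi_{k-1}\Homeo(S^1\times D^3)$, then all the $z_{m'}$ vanish on it, and its coefficients are zero. Since $k\geq1$ is arbitrary, Theorem~\ref{thmmain} is proved for $S^1\times D^3$.
\eop

\noindent{\sc Proof of Corollary~\ref{corknots}: }
The exterior of the linear disk is $S^1\times D^3$, and the space $\Omega^2SO(2)$ of its normal framings relative to the boundary is contractible. Isotopy extension gives an exact sequence
$$\pi_k\mathcal E\longrightarrow\pi_{k-1}\Diff(S^1\times D^3)\stackrel{i}{\longrightarrow}\pi_{k-1}\Diff(D^4).$$
A small ball in $S^1\times D^3$ provides a section $i'$ of $i$. By the Alexander trick, $\zeta_m$ and $\zeta_m-i'i(\zeta_m)$ have the same image in $\pi_{k-1}\Homeo(S^1\times D^3)$. So the kernel of $i$ has infinite rank. The group $\pi_k\mathcal E$ maps onto it, and it is abelian because $\mathcal E$ is an $H$-space.
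\eop

For the two other kinds of manifolds, it is now enough to find a smooth embedding of $S^1\times D^3$ into $M$ such that extension by the identity is injective on the homotopy groups of $\Homeo$.

\subsection{The torus}

The next lemma belongs to a classical circle of ideas; see \cite{BLR}. We include a proof that works in all dimensions.

\begin{lemma}\label{lemtorus}
For any compact connected manifold $Y$ and for any $j\geq0$, the map
$$\pi_j\Homeo(Y\times[0,1])\to\pi_j\Homeo(Y\times\RR/\ZZ)$$
is injective.
\end{lemma}
\bp
Let $(f_b)_{b\in S^j}$ be a based family in $\Homeo(Y\times[0,1])$ that extends to a family $(g_b)_{b\in D^{j+1}}$ in $\Homeo(Y\times\RR/\ZZ)$. Lift the latter to a family $\tilde g_b$ of periodic homeomorphisms of $Y\times\RR$, which is the identity at the base point. For $b\in S^j$, the map $\tilde g_b$ is the product of all the integer translates of $f_b$. (When $j=0$ and $Y$ is closed, one may first have to compose $g$ with a loop of rotations.)

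The topological isotopy extension theorem with parameters \cite{EK,Si} gives a based family $(\ell_b)_{b\in D^{j+1}}$ of homeomorphisms of $Y\times\RR$, fixing the boundary and supported in some $Y\times\,]-L,L[$, such that $\ell_b=\tilde g_b$ on $Y\times\{0\}$. Let $\ell_b^{(N)}$ be the translate of $\ell_b$ by an integer $N>2L$. Then
$$\bigl(\ell_b\,\ell_b^{(N)}\bigr)^{-1}\tilde g_b$$
is the identity on $Y\times\{0,N\}$. So it restricts to a family in $\Homeo(Y\times[0,N])$, parametrised by the disk.

For $b\in S^j$, the map $\ell_b$ fixes $Y\times\{0\}$, and it splits into a part $\ell_b^-$ supported in $Y\times[-L,0]$ and a part $\ell_b^+$ supported in $Y\times[0,L]$. The boundary of our disk gives the relation
$$N[f]=[\ell^+]+[\ell^-]$$
in the abelian group $\pi_j\Homeo(Y\times[0,1])$. This holds for all large $N$, so that $[f]=0$.
\eop

Apply the lemma to $Y=S^1\times D^2$, to $Y=\TT^2\times[0,1]$ and to $Y=\TT^3$. This shows that the inclusions
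$$S^1\times D^3\subset\TT^2\times D^2\subset\TT^3\times[0,1]\subset\TT^4$$
are injective on the homotopy groups of $\Homeo$, and it proves Theorem~\ref{thmmain} for $\TT^4$.
\eop

\subsection{Negatively curved manifolds}

The following argument goes back to Farrell and Jones \cite{FJ}. It is the way Budney and Gabai \cite{BG2} pass from $S^1\times D^3$ to hyperbolic manifolds. For variable curvature, compare \cite{Niu}.

Let $M$ be closed, oriented and negatively curved. A shortest closed geodesic is simple. Let $N\cong S^1\times D^3$ be a small tubular neighborhood of it, and let $\gamma$ be a corresponding deck transformation of the universal cover $\tilde M$. Add the sphere at infinity to $\tilde M$, remove the two ends of the axis of $\gamma$, and take the quotient by $\gamma$. The normal exponential map of the axis identifies the resulting space $\overline M$ with $S^1\times D^3$, in such a way that $N$ lifts to a concentric copy; see \cite{FO}. A family of $\gamma$-equivariant homeomorphisms of $\tilde M$ at uniformly bounded distance from the identity extends by the identity at infinity. So it induces a family in $\Homeo(\overline M)$.

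Let $(f_b)_{b\in S^j}$ be a based family in $\Homeo(N)$ whose extension to $M$ bounds a family over $D^{j+1}$. Lift the latter to $\tilde M$, starting with the identity at the base point. These lifts commute with $\pi_1(M)$, so that they are at uniformly bounded distance from the identity. Since $\pi_1(M)$ has trivial center, a homeomorphism has at most one lift that commutes with $\pi_1(M)$. For $b\in S^j$, this lift is the one supported in the preimage of $N$. Let $\hat f_b$ be the induced homeomorphism of $\overline M$. The family $(\hat f_b)_{b\in S^j}$ is null-homotopic in $\Homeo(\overline M)$.

The preimage of $N$ in $\tilde M/\gamma$ consists of the concentric copy of $N$ and of a locally finite family of tubes $\RR\times D^3$, because a nontrivial power of $\gamma$ preserves only one geodesic. On each of these tubes, $\hat f_b$ is the periodic lift $\tilde f_b$ of $f_b$. Extend $\tilde f_b$ by the identity to $\RR^4$, and replace it on every tube by
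$$x\longmapsto t\,\tilde f_b(x/t),\qquad t\in\,]0,1].$$
These homeomorphisms are supported in the tubes, and they move points by at most a constant times $t$. So they define a homotopy in $\Homeo(\overline M)$ from $(\hat f_b)$ to the extension of $(f_b)$ by the identity of $\overline M\setminus N$.

Since $\overline M\setminus N$ is a collar, $(f_b)$ is null-homotopic in $\Homeo(N)$. Thus $\pi_j\Homeo(N)\to\pi_j\Homeo(M)$ is injective for every $j$. With Subsection~\ref{subspheres}, this finishes the proof of Theorem~\ref{thmmain}.
\eop

\end{document}
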